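\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\def\H{{\mathbb H}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\G{{\Gamma}}
\def\g{{\gamma}}
\def\GH{{\G\backslash\H}}
\def\ee{{\varepsilon}}
\def\Im{\mathrm{Im}}
\def\SL{\mathrm{SL}}
\def\lqs{\leqslant}
\def\gqs{\geqslant}
\newcommand{\e}{\eqref}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}

\title{Algebraic independence of Maass forms and of non-holomorphic Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Laplace eigenfunctions of moderate growth on a hyperbolic surface of finite area are shown to be algebraically independent whenever they are linearly independent modulo constants. For spectral parameters that are not integers, the same holds for all of their Maass derivatives. It follows that Maass cusp forms, and non-constant eigenfunctions on compact hyperbolic surfaces, satisfy no algebraic differential equations except those implied by the eigenvalue equation.
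\end{abstract}

\section{Introduction}
\subsection{Automorphic eigenfunctions}
Let $\G$ be a discrete subgroup of $\SL_2(\R)$ for which the quotient $\GH$ of the upper half plane has finite area. The quotient may be compact, and $\G$ need not be arithmetic. Write $z=x+iy$, let $d$ be the hyperbolic distance, fix a point $o\in\H$ and put
\begin{equation*}
\Delta:=-y^2\left(\frac{\partial^2}{\partial x^2}+\frac{\partial^2}{\partial y^2}\right),\qquad \rho(z):=d(z,\G o).
\end{equation*}
By an {\em automorphic eigenfunction} we mean a smooth $\G$-invariant function $f:\H\to\C$ satisfying
\begin{equation}\label{defn}
\Delta f=\lambda f,\qquad f(z)\ll e^{\alpha\rho(z)}
\end{equation}
for some $\lambda=s(1-s)\in\C$ and $\alpha\gqs 0$. We call $\alpha$ an {\em exponent} of $f$. The second condition is the usual polynomial growth at the cusps. All eigenfunctions on a compact quotient are examples, as are the Maass cusp forms and the Eisenstein series of \cite{Iw}. For $\G=\SL_2(\Z)$ the Eisenstein series is the continuation in $s$ of
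\begin{equation*}
E(z,s):=\frac12\sum_{\gcd(c,d)=1}\frac{y^s}{|cz+d|^{2s}}.
\end{equation*}

The derivatives of $f$ are conveniently arranged with the operators of Maass,
\begin{equation*}
R_{2k}:=2iy\,\partial_z+k,\qquad L_{2k}:=-2iy\,\partial_{\ov z}-k\qquad(k\in\Z).
\end{equation*}
For $k\gqs 0$ the functions
\begin{equation*}
R^kf:=R_{2k-2}\cdots R_2R_0f,\qquad L^kf:=L_{2-2k}\cdots L_{-2}L_0f
\end{equation*}
are Maass forms of weights $2k$ and $-2k$. By the eigenvalue equation, every partial derivative of $f$ is a linear combination of these with coefficients in $\C(y)$. Set
\begin{equation}\label{kappa}
\mu_k(\lambda):=\lambda+k(k-1),\qquad
\kappa(\lambda):=\begin{cases}\infty&\text{if }s\notin\Z;\\ h-1&\text{if }\lambda=h(1-h)\text{ with }h\in\Z_{\gqs 1}.\end{cases}
\end{equation}
Since $\mu_k(\lambda)=(k-s)(k-1+s)$, we have $\mu_k(\lambda)\neq0$ for $1\lqs k\lqs\kappa(\lambda)$.

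The problem we consider is to find all polynomial relations among automorphic eigenfunctions, and to decide whether they satisfy any nonlinear differential equations. In neighboring settings there are many such relations. On a round sphere or a flat torus, a product of eigenfunctions is a finite sum of eigenfunctions. Holomorphic modular forms satisfy identities such as $E_4^2=E_8$, and those among Hecke eigenforms of level one were classified by Duke \cite{Du} and Ghate \cite{Gh}. Holomorphic automorphic functions and forms also satisfy algebraic differential equations of order three \cite{Ma,Res}. When $s$ is an integer, $E(z,s)$ is built from Eichler integrals \cite{Br}, whose algebraic relations are understood through the theory of iterated integrals \cite{Mat}.

For other eigenvalues, the earlier results known to us concern quadratic expressions. Bryant \cite{Bry} proved that a surface of constant negative curvature has no minimal immersion into a sphere. This excludes one system of quadratic relations among eigenfunctions with a common eigenvalue. The spectral coefficients of the square of a Maass form were bounded by Sarnak \cite{Sa} and by Bernstein and Reznikov \cite{BR}, and Reznikov \cite{Rez} showed that infinitely many of them are nonzero. For generic Euclidean domains, the squares of the Dirichlet eigenfunctions are linearly independent \cite{PS}. Perturbation arguments of that kind give no information about a specified surface.

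\subsection{Main results}
Our first theorem shows that, for every $\G$, all polynomial relations among automorphic eigenfunctions come from linear ones.

\begin{theorem}\label{main}
Let $f_1,\dots,f_m$ be automorphic eigenfunctions for $\G$ with eigenvalues $\lambda_1,\dots,\lambda_m$, not necessarily distinct. Suppose that $1,f_1,\dots,f_m$ are linearly independent. Then the functions
\begin{equation}\label{family}
f_j,\qquad R^kf_j,\qquad L^kf_j\qquad\quad\bigl(1\lqs j\lqs m,\ \ 1\lqs k\lqs\kappa(\lambda_j)\bigr)
\end{equation}
are algebraically independent over $\C$.
\end{theorem}

For example, on a compact hyperbolic surface the first $m$ non-constant members of an orthonormal basis of real eigenfunctions give a map to $\R^m$ with Zariski dense image, for every $m$. For $\SL_2(\Z)$, the members of a basis of Maass cusp forms and the series $E(z,3/2)$, $E(z,2)$, $E(z,5/2),\dots$ together form an algebraically independent set.

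The range of $k$ in \e{family} cannot be increased in general. The formulas in \cite[Sects. 1.1, 2]{OS} give $R^2E(z,2)=6y^2E_4(z)$ and $R^4E(z,4)=840y^4E_8(z)$, so that
\begin{equation*}
70\bigl(R^2E(z,2)\bigr)^2=3R^4E(z,4).
\end{equation*}

When the spectral parameters are not integers, the field of coefficients may be greatly enlarged. Let $U\subseteq\H$ be a nonempty connected open set. By a {\em differential field on $U$} we mean a field of quotients of complex valued real analytic functions on $U$ that contains $\C$ and is closed under $\partial_z$ and $\partial_{\ov z}$. A function is {\em differentially algebraic} if it lies in such a field of finite transcendence degree over $\C$.

\begin{theorem}\label{diff}
Let $f_1,\dots,f_m$ be linearly independent automorphic eigenfunctions for $\G$ with eigenvalues $s_j(1-s_j)$, where no $s_j$ is an integer. Let $\F$ be a differential field on $U$ of finite transcendence degree over $\C$. Then
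\begin{equation*}
f_j,\qquad \partial_z^kf_j,\qquad\partial_{\ov z}^kf_j\qquad\quad(1\lqs j\lqs m,\ \ k\gqs1)
\end{equation*}
are algebraically independent over $\F$.
\end{theorem}

The mixed derivatives are determined by the eigenvalue equations, so Theorem \ref{diff} says that these equations imply all other algebraic differential equations over $\F$. We may choose $\F$ to contain $x$, $y$ and any finite collection of holomorphic automorphic forms, Eichler integrals, their conjugates, exponentials and Bessel functions. In particular, a Maass cusp form has no finite algebraic expression in terms of such functions.

\begin{cor}\label{dich}
A nonzero automorphic eigenfunction with eigenvalue $s(1-s)$ is differentially algebraic if and only if $s\in\Z$.
\end{cor}

Two further consequences of Theorem \ref{main} are proved in Section \ref{apps}.

\begin{cor}\label{prod}
Let $f_1,\dots,f_m$ be as in Theorem \ref{main} and let $P$ be a polynomial of degree at least $2$. Then $P(f_1,\dots,f_m)$ is not a finite sum of automorphic eigenfunctions.
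\end{cor}

\begin{cor}\label{conf}
A weakly conformal map from a compact hyperbolic surface to $\R^N$, each of whose coordinates is a finite sum of Laplace eigenfunctions, is constant.
\end{cor}

Thus a compact hyperbolic surface has no isometric immersion of finite type, in the sense of Chen \cite{Ch}, into any Euclidean space. For compact surfaces this extends Bryant's theorem from one eigenvalue to any finite number. Theorem \ref{main} also shows that the products $f_jf_l$ with $j\lqs l$ are linearly independent when $f_1,\dots,f_m$ is a real basis of an eigenspace. This is the strong Arnold hypothesis of Colin de Verdi\`ere \cite{CdV} for perturbations by a potential, which therefore holds for every eigenvalue of every compact hyperbolic surface.

To prove Theorem \ref{main} we treat $z$ and $\ov z$ as independent variables $z$ and $w$. This continuation is classical \cite{Ve}, and it is the basis of the estimates in \cite{Sa,BR}. As $w$ approaches a hyperbolic fixed point $\xi$, the continued function $f(z,w)$ grows logarithmically, at a rate given by a period attached to the closed geodesic. The functions $R^kf$ with $k\gqs1$ have limits there. When $\xi$ is moved by a suitable small amount $\ee$, the limit of $Rf$ changes by a multiple of $\ee\log|\ee|$, to first approximation, while the higher limits change by $O(\ee)$. No polynomial relation is compatible with these two rates. The idea that periods obstruct Lipschitz regularity in this way appears in the work of Hurder and Katok \cite{HK} on Anosov foliations.

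\section{Eigenfunctions in two complex variables}\label{two}
Let $\H^-$ be the lower half plane. A holomorphic function on $\H\times\H^-$ that vanishes at all points $(z,\ov z)$ is zero, and we use this to extend identities without further comment. The next lemma is well known, but the proof is short enough to include.

\begin{lemma}\label{ext}
For each automorphic eigenfunction $f$ there is a unique holomorphic function $f(z,w)$ on $\H\times\H^-$ with $f(z,\ov z)=f(z)$. It satisfies
\begin{equation}\label{pde}
(z-w)^2\,\partial_z\partial_wf=\lambda f,\qquad f(\g z,\g w)=f(z,w)\quad(\g\in\G).
\end{equation}
\end{lemma}
\begin{proof}
In the coordinate $\zeta=(z-i)/(z+i)$ we have $\Delta=-(1-|\zeta|^2)^2\partial_\zeta\partial_{\ov\zeta}$. Each term of the Fourier series of $f$ on the circles $|\zeta|=r$ is an eigenfunction that is smooth at $0$. Hence
\begin{equation}\label{polar}
f=a_0\Phi_0(\zeta\ov\zeta)+\sum_{k=1}^\infty\bigl(a_k\zeta^k+a_{-k}\ov\zeta^{\,k}\bigr)\Phi_k(\zeta\ov\zeta),
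\end{equation}
where $\Phi_k$ is the solution of $t\Phi''+(k+1)\Phi'=-\lambda(1-t)^{-2}\Phi$ that is holomorphic for $|t|<1$ and equals $1$ at $t=0$. Integrating this equation gives
\begin{equation*}
\Phi_k'(t)=-\lambda\int_0^1\frac{v^k\,\Phi_k(vt)}{(1-vt)^2}\,dv.
\end{equation*}
On $|t|\lqs r<1$ we therefore have $\max|\Phi_k-1|\lqs|\lambda|(k+1)^{-1}(1-r)^{-2}\max|\Phi_k|$, and so $\Phi_k\to1$ uniformly there as $k\to\infty$. The Fourier coefficients of $f$ on each circle are bounded, which now implies $a_{\pm k}\ll_r r^{-k}$ for every $r<1$. Consequently \e{polar} converges uniformly on compact subsets of the bidisc when $\ov\zeta$ is replaced by the independent variable $(w+i)/(w-i)$. The identities \e{pde} are true for $w=\ov z$ and hence everywhere.
\end{proof}

Put $A_0=B_0:=f(z,w)$ and define
\begin{equation*}
A_{k+1}:=\left(\partial_z+\frac{2k}{z-w}\right)A_k,\qquad B_{k+1}:=\left(\partial_w+\frac{2k}{w-z}\right)B_k\qquad(k\gqs0).
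\end{equation*}
Comparing with the Maass operators shows that
\begin{equation}\label{RL}
R^kf=(z-w)^kA_k,\qquad L^kf=(w-z)^kB_k\qquad\text{when}\quad w=\ov z.
\end{equation}

\begin{lemma}\label{ops}
For $k\gqs1$ and $\g\in\G$,
\begin{gather}
\partial_wA_k=\frac{\mu_k(\lambda)}{(z-w)^2}A_{k-1},\qquad\partial_zB_k=\frac{\mu_k(\lambda)}{(z-w)^2}B_{k-1},\label{lower}\\
A_k(\g z,\g w)=\g'(z)^{-k}A_k(z,w),\qquad B_k(\g z,\g w)=\g'(w)^{-k}B_k(z,w).\label{trans}
\end{gather}
\end{lemma}
\begin{proof}
By symmetry it is enough to treat $A_k$. The case $k=1$ of \e{lower} is \e{pde}. If \e{lower} holds for $k$ then
\begin{equation*}
\partial_wA_{k+1}=\left(\partial_z+\frac{2k}{z-w}\right)\frac{\mu_kA_{k-1}}{(z-w)^2}+\frac{2kA_k}{(z-w)^2}=\frac{(\mu_k+2k)A_k}{(z-w)^2},
\end{equation*}
and $\mu_k+2k=\mu_{k+1}$. Formula \e{trans} follows by induction from the identity
\begin{equation*}
\frac{(cz+d)^2}{z-w}-c(cz+d)=\frac1{\g z-\g w},
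\end{equation*}
where $(c,d)$ is the bottom row of $\g$.
\end{proof}

The same induction shows, for any $g\in\SL_2(\R)$ with bottom row $(c,d)$, that
\begin{equation}\label{cov}
(R^kf)(gz)=u^k\,R^k(f\circ g)(z),\qquad(L^kf)(gz)=u^{-k}\,L^k(f\circ g)(z),\qquad u:=\frac{cz+d}{c\ov z+d}.
\end{equation}

\section{Bounds along geodesics}\label{bounds}
Write $[z,z']$ for the geodesic segment joining $z,z'\in\H$ and define its {\em depth} to be
\begin{equation*}
D(z,z'):=\max\bigl\{\rho(p):p\in[z,z']\bigr\}.
\end{equation*}
The depth measures excursions into the cusps and is bounded when $\GH$ is compact. We will use two standard facts of hyperbolic geometry; see \cite[Chaps. II.2, III.H.1]{BH}.
\begin{itemize}
\item[(G1)] If the endpoints of a segment are each moved by at most $r$, then the old and new segments are within distance $r$ of each other. Each side of a geodesic triangle is within distance $1$ of the union of the other two.
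\item[(G2)] For every $\theta>0$ there exist $r$ and $T$ with the following property. A finite or doubly infinite broken geodesic, whose pieces have length at least $T$ and meet at angles at least $\theta$, is at Hausdorff distance at most $r$ from a geodesic with the same endpoints.
\end{itemize}

In this section $f$ is an automorphic eigenfunction with exponent $\alpha$, and implied constants may depend on $f$. The interior gradient estimate for $\Delta-\lambda$ is the same on all hyperbolic discs of radius $1$, so \e{defn} implies
\begin{equation}\label{grad}
|f(z)|+y|\partial_zf(z)|+y|\partial_{\ov z}f(z)|\ll e^{\alpha\rho(z)}.
\end{equation}
Given a unit speed geodesic $p:[0,T]\to\H$, put
\begin{equation*}
\varphi(a,b):=f\bigl(p(a),\ov{p(b)}\bigr)\qquad(0\lqs a\lqs b\lqs T).
\end{equation*}
We have $|p'|=\Im(p)$ and
\begin{equation}\label{dist}
|z-\ov{z'}|^2=4\,\Im(z)\,\Im(z')\cosh^2\bigl(d(z,z')/2\bigr).
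\end{equation}
So \e{pde} gives the basic inequality
\begin{equation}\label{mixed}
|\partial_a\partial_b\varphi(a,b)|\lqs|\lambda|\,e^{-(b-a)}|\varphi(a,b)|.
\end{equation}

\begin{lemma}\label{size}
For all $z,z'\in\H$ we have $f(z,\ov{z'})\ll\bigl(1+d(z,z')\bigr)e^{\alpha D(z,z')}$.
\end{lemma}
\begin{proof}
Let $p$ parametrize $[z,z']$ and let $M$ be the maximum of the left side of \e{grad} on this segment. Let $N(t)$ be the maximum of $|\partial_a\varphi|$ and $|\partial_b\varphi|$ over $b-a\lqs t$. Then
\begin{equation}\label{phi}
|\varphi(a,b)|\lqs M+(b-a)N(b-a).
\end{equation}
Integrating \e{mixed} from the diagonal $a=b$ shows
\begin{equation*}
N(t)\lqs M+|\lambda|\int_0^te^{-v}\bigl(M+vN(v)\bigr)\,dv.
\end{equation*}
Gronwall's inequality gives $N(t)\lqs(1+|\lambda|)e^{|\lambda|}M$, and the lemma follows from \e{phi}.
\end{proof}

The next lemma shows that $f(z,\ov{z'})$ behaves like an integral over $[z,z']$, with an error that has a smaller exponent than $f$. Set
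\begin{equation*}
\alpha^-:=\max(\alpha-1/2,\,0).
\end{equation*}

\begin{lemma}\label{add}
Let $r>0$ and let $z_1,z_2,z_3\in\H$ all satisfy $\rho(z_l)\lqs r$. The following hold with implied constants depending only on $f$ and $r$.
\begin{enumerate}
\item If $d(z_1,z_1')\lqs r$ and $d(z_2,z_2')\lqs r$, then
$f(z_1',\ov{z_2'})=f(z_1,\ov{z_2})+O\bigl(e^{\alpha^-D(z_1,z_2)}\bigr)$.
\item If $z_2$ is within distance $r$ of $[z_1,z_3]$, then
$f(z_1,\ov{z_3})=f(z_1,\ov{z_2})+f(z_2,\ov{z_3})+O\bigl(e^{\alpha^-D(z_1,z_3)}\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p:[0,T]\to\H$ parametrize a segment of depth $D$, and suppose $\rho(p(c))\lqs2r$. For $a\lqs c\lqs b$ and $t=b-a$, the subsegment from $p(a)$ to $p(b)$ has depth at most $\min(t+2r,D)$. Lemma \ref{size} and \e{mixed} therefore give
\begin{equation}\label{key}
\partial_a\partial_b\varphi(a,b)\ll(1+t)\,e^{-t+\alpha\min(t,D)}\lqs(1+t)\,e^{-t/2}e^{\alpha^-D}.
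\end{equation}
If $c=0$, integrating \e{key} in $b$ shows $\partial_a\varphi(0,T)\ll e^{\alpha^-D}$. This means that
\begin{equation*}
\Im(z)\,\bigl|\partial_zf(z,\ov{z'})\bigr|\ll e^{\alpha^-D(z,z')}\qquad\text{when}\quad\rho(z)\lqs2r.
\end{equation*}
Taking $c=T$ gives the corresponding bound in the second variable. Now move $z_1$ to $z_1'$ and then $z_2$ to $z_2'$ along geodesics. By (G1) the depth changes by at most $r$, and we obtain (i).

For (ii), part (i) lets us assume that $z_2=p(c)$ is on $[z_1,z_3]$. Then
\begin{equation*}
\varphi(0,T)-\varphi(0,c)-\varphi(c,T)=-\varphi(c,c)-\int_0^c\int_c^T\partial_a\partial_b\varphi(a,b)\,db\,da,
\end{equation*}
and the right side is $O(e^{\alpha^-D})$ by \e{key}.
\end{proof}

\section{Periods}\label{periods}
\subsection{The period of a hyperbolic element}
Let $\g\in\G$ be hyperbolic and let $z_0$ be on its axis, with $\rho(z_0)\lqs r$. The segments $[z_0,\g^nz_0]$ for $n\gqs1$ all have the same depth. By Lemma \ref{add}(ii) and \e{pde}, the numbers $t_n:=f(z_0,\ov{\g^nz_0})$ satisfy
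\begin{equation*}
|t_{n+n'}-t_n-t_{n'}|\lqs C\qquad\text{with}\quad C\ll_r e^{\alpha^-D(z_0,\g z_0)}.
\end{equation*}
For any such sequence, $t_n/n$ has a limit $\tau$ and $|t_n-n\tau|\lqs C$. We call this limit the {\em period} $\tau_f(\g)$. The case $n=1$ is
\begin{equation}\label{per1}
\tau_f(\g)=f(z_0,\ov{\g z_0})+O_r\bigl(e^{\alpha^-D(z_0,\g z_0)}\bigr),
\end{equation}
with an implied constant independent of $\g$. For fixed $\g$, $z\in\H$ and $w\in\H^-$, Lemma \ref{add}(i) gives
\begin{equation}\label{per2}
f(z,\g^nw)=n\,\tau_f(\g)+O(1)\qquad(n\gqs1).
\end{equation}
It is clear from \e{per2} that $\tau_f(\g)$ is independent of $z_0$, is unchanged when $\g$ is conjugated in $\G$, and is linear in $f$ on each eigenspace.

\subsection{The span of the periods}
\begin{prop}\label{span}
Let $f_1,\dots,f_m$ be as in Theorem \ref{main}. Then the vectors
\begin{equation*}
\tau(\g):=\bigl(\tau_{f_1}(\g),\dots,\tau_{f_m}(\g)\bigr),\qquad\g\in\G\text{ hyperbolic},
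\end{equation*}
span $\C^m$.
\end{prop}

This resembles the theorem of Guillemin and Kazhdan \cite{GK} on functions whose integrals over closed geodesics vanish, and the first step of the proof is the closing argument of Liv\v sic \cite{Li}. We also need Hopf's theorem \cite{Ho}: if $\GH$ has finite area, then the diagonal action of $\G$ on $\R\times\R$ is ergodic for Lebesgue measure. A bounded holomorphic function on $\H\times\H^-$ is the Poisson integral of a unique element of $L^\infty(\R\times\R)$. Hopf's theorem therefore implies, as in \cite{Ad}, that
\begin{equation}\label{hopf}
\text{every bounded $\G$-invariant holomorphic function on $\H\times\H^-$ is constant.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{span}]
Suppose that $\sum_jc_j\tau_{f_j}(\g)=0$ for all hyperbolic $\g$. It suffices to show that $F:=\sum_jc_jf_j$ is constant. Collect terms to write $F=F_1+\cdots+F_q$, where the $F_l$ are automorphic eigenfunctions with distinct eigenvalues. Then $\sum_l\tau_{F_l}(\g)=0$ for all hyperbolic $\g$. Let $\alpha$ be any common exponent of $F_1,\dots,F_q$.

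Remove from $\H$ a $\G$-invariant family of open horodiscs with disjoint closures, one at each parabolic fixed point, and call the remaining set $\mathcal C$. Then $\rho$ is bounded on $\mathcal C$. We first show that
\begin{equation}\label{close}
F(z,\ov{z'})\ll e^{\alpha^-D(z,z')}\qquad(z,z'\in\mathcal C).
\end{equation}
By Lemma \ref{add}(i) and $\G$-invariance, we need only consider $z=o$ and $z'=go$ with $g\in\G$. If the bound fails, there is a sequence $g_n\in\G$ with
\begin{equation}\label{fail}
\bigl|F(o,\ov{g_no})\bigr|\,e^{-\alpha^-D(o,g_no)}\to\infty.
\end{equation}
Then $d(o,g_no)\to\infty$, and on a subsequence $g_no\to\xi$ and $g_n^{-1}o\to\eta$ for some $\xi,\eta\in\R\cup\{\infty\}$. Every $\G$-orbit on the boundary is infinite, so we may choose $\sigma\in\G$ with $\sigma^{-1}\eta\neq\xi$. Put $\g_n:=g_n\sigma$. The points $\g_no$ and $\g_n^{-1}o$ have different limits, so the angle they subtend at $o$ is bounded below for large $n$. Apply (G2) to the broken geodesic with vertices $\g_n^lo$ for $l\in\Z$. It shows that, for large $n$, the element $\g_n$ is hyperbolic and its axis passes within a bounded distance of $o$. Now \e{per1} and Lemma \ref{add}(i) give
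\begin{equation*}
F(o,\ov{g_no})=\sum_l\tau_{F_l}(\g_n)+O\bigl(e^{\alpha^-D(o,g_no)}\bigr).
\end{equation*}
The sum is zero, contradicting \e{fail}. This proves \e{close}.

If there are no cusps then $\mathcal C=\H$ and $D$ is bounded, so $F$ is constant by \e{hopf}. Otherwise we show next that $\alpha^-$ is also a common exponent of the $F_l$. Conjugate $\G$ so that a given horodisc is $\{y>1\}$. There $\rho(z)=\log y+O(1)$. A segment joining two points $z,z'$ of the line $y=1$ rises to height $O(|z-\ov{z'}|)$. By \e{close}, the function
\begin{equation*}
G(z,w):=F(z,w)\,(z-w)^{-\alpha^-}
\end{equation*}
is therefore bounded when $\Im(z)=1$ and $\Im(w)=-1$. It is holomorphic on $\H\times\H^-$. On the region $\Im(z)\gqs1$, $\Im(w)\lqs-1$ it has polynomial growth in each variable, by Lemma \ref{size} and \e{dist}. The Phragm\'en--Lindel\"of principle, applied in $w$ and then in $z$, shows that $G$ is bounded on this region. Cauchy's estimates now give $\Delta^nF(z)\ll_ny^{\alpha^-}$ for $y\gqs2$ and each $n\gqs0$. Every $F_l$ is a polynomial in $\Delta$ applied to $F$, and so $F_l(z)\ll y^{\alpha^-}$. As this holds at every cusp, $\alpha^-$ is a common exponent.

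After finitely many repetitions we may take $\alpha=0$. Then \e{close} says that $|F(z,\ov{z'})|\lqs C$ for $z,z'\in\mathcal C$ and some constant $C$. Fix $z\in\mathcal C$ and apply the Phragm\'en--Lindel\"of principle in each horodisc. This gives the same bound $C$ for all $z'\in\H$. Fixing $z'$ and doing the same with $z$ shows that $|F|\lqs C$ on $\H\times\H^-$. Hence $F$ is constant by \e{hopf}.
\end{proof}

\section{Boundary values of the raised functions}\label{bdry}
Let $\mathcal H$ be the set of fixed points of hyperbolic elements of $\G$. It is countable, and we assume in this section that $\infty\notin\mathcal H$.

\subsection{Existence and variation}
Fix an automorphic eigenfunction $f$ and a point $z\in\H$, and put
\begin{equation*}
\Omega_D:=\bigl\{w\in\H^-:D(z,\ov w)\lqs D\bigr\}.
\end{equation*}

\begin{lemma}\label{cont}
For all $k\gqs1$ and $D>0$, the function $w\mapsto A_k(z,w)$ extends continuously to the closure of $\Omega_D$ in $\C$.
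\end{lemma}
\begin{proof}
We prove uniform continuity on bounded subsets of $\Omega_D$, for all $D$, by induction on $k$. Take $w_1,w_2$ in such a subset with $0<\ee:=|w_1-w_2|\lqs1/2$, and join them by the geodesic arc in $\H^-$. This arc lies in $\Omega_{D+1}$ by (G1), and its Euclidean length is at most $\pi\ee/2$. On it we have
\begin{equation*}
A_0(z,w)\ll1+\bigl|\log|\Im(w)|\bigr|
\end{equation*}
by Lemma \ref{size} and \e{dist}. On any complete geodesic, $|\Im(w)|$ is at least $2/\pi$ times the Euclidean arc length from $w$ to the real line. Integrating \e{lower} along our arc therefore gives
\begin{equation*}
A_1(z,w_1)-A_1(z,w_2)\ll\ee\log(1/\ee).
\end{equation*}
For $k\gqs2$ the induction hypothesis shows that $A_{k-1}$ is bounded on bounded subsets of $\Omega_{D+1}$. Then \e{lower} gives $A_k(z,w_1)-A_k(z,w_2)\ll\ee$.
\end{proof}

The ray from $z$ to any $\xi\in\mathcal H$ is asymptotic to the axis of a hyperbolic element, so $\rho$ is bounded on it. Hence $\xi$ is in the closure of $\Omega_D$ for all large $D$, and Lemma \ref{cont} defines $A_k(z,\xi)$ for $k\gqs1$, independently of $D$. Taking limits in \e{trans} gives
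\begin{equation}\label{transb}
A_k(\g z,\g\xi)=\g'(z)^{-k}A_k(z,\xi)\qquad(\g\in\G,\ \xi\in\mathcal H).
\end{equation}

\begin{lemma}\label{vary}
Let $\g\in\G$ be hyperbolic with attracting fixed point $\xi$, and let $\eta\in\mathcal H$ not be fixed by $\g$. Put $\xi_n:=\g^n\eta$ and $\ee_n:=\xi_n-\xi$, so that $\ee_n$ is nonzero and tends to zero exponentially. Then, as $n\to\infty$,
\begin{equation}\label{vareq}
A_k(z,\xi_n)-A_k(z,\xi)=\frac{\ee_n}{(z-\xi)^2}\times
\begin{cases}n\lambda\,\tau_f(\g)+O(1)&\text{if }k=1;\\ \mu_k(\lambda)A_{k-1}(z,\xi)+o(1)&\text{if }k\gqs2.\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
Let $\ell$ be the geodesic in $\H^-$ from $\xi$ to $\eta$, with unit speed parametrization $w(t)$ for $t\in\R$. Both its ends are in $\mathcal H$, so $\rho(\ov{w(t)})$ is bounded. The segments from $z$ to $\ov{\g^nw(0)}$ stay within a bounded distance of the axis of $\g$. By (G1) there is a single $D$ such that $\g^n\ell\subseteq\Omega_D$ for all $n\gqs1$. The semicircle $\g^n\ell$ runs from $\xi$ to $\xi_n$, and \e{lower} with Lemma \ref{cont} gives
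\begin{equation}\label{integ}
A_k(z,\xi_n)-A_k(z,\xi)=\mu_k(\lambda)\int_{\g^n\ell}\frac{A_{k-1}(z,w)}{(z-w)^2}\,dw.
\end{equation}
The path has Euclidean length $\pi|\ee_n|/2$ and shrinks to $\xi$. So the case $k\gqs2$ follows from the continuity of $A_{k-1}$.

For $k=1$, formula \e{per2} and repeated use of Lemma \ref{add}(i) along $\g^n\ell$ show that
\begin{equation}\label{along}
A_0\bigl(z,\g^nw(t)\bigr)=n\,\tau_f(\g)+O(1+|t|),
\end{equation}
uniformly in $n$ and $t$. Let $(c_n,d_n)$ be the bottom row of $\g^n$. Then
\begin{equation*}
(\g^n)'(w)=\frac1{(c_nw+d_n)^2},\qquad\ee_n=\frac{\eta-\xi}{(c_n\eta+d_n)(c_n\xi+d_n)}.
\end{equation*}
The point $-d_n/c_n=\g^{-n}\infty$ tends to the repelling fixed point of $\g$, which is not in the closure of $\ell$. Therefore $(\g^n)'(w)\ll|\ee_n|$ on $\ell$ for large $n$. Also $w'(t)\ll e^{-|t|}$, so the error term in \e{along} contributes $O(|\ee_n|)$ to \e{integ}. The main term contributes
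\begin{equation*}
\frac{n\lambda\,\tau_f(\g)\,\ee_n}{(z-\xi)(z-\xi_n)}.
\end{equation*}
Since $n\ee_n\to0$, this completes the proof.
\end{proof}

\subsection{Independence on the boundary}
Let $f_1,\dots,f_m$ be as in Theorem \ref{main}, and write $A_{j,k}$ and $B_{j,k}$ for the functions $A_k$ and $B_k$ made from $f_j$. We use $\mathbf A$ and $\mathbf B$ for the families of these with $1\lqs j\lqs m$ and $1\lqs k\lqs\kappa(\lambda_j)$. Let $\mathbf X=(X_{j,k})$ be variables with the same index set, and give $X_{j,k}$ the weight $k$. A polynomial is {\em isobaric} if all its monomials have the same weight.

\begin{prop}\label{leaf}
Let $P(\mathbf X)$ be an isobaric polynomial and let $\eta\in\mathcal H$. If $P(\mathbf A(z,\eta))=0$ for all $z\in\H$, then $P=0$.
\end{prop}
\begin{proof}
Say that $P$ {\em vanishes at} $\eta$ if $P(\mathbf A(z,\eta))=0$ for all $z$. Suppose the proposition is false. Among all nonzero isobaric polynomials that vanish at some point of $\mathcal H$, let $P$ have the least weight. It is not constant.

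If $P$ vanishes at $\eta$, then it vanishes at every point of $\G\eta$ by \e{transb}. Let $\g\in\G$ be any hyperbolic element, with attracting fixed point $\xi$. As $\G\eta$ is infinite, we may assume that $\g$ does not fix $\eta$. Then $P$ vanishes at each $\xi_n=\g^n\eta$, and hence also at $\xi$ by Lemma \ref{vary}. The differences in \e{vareq} are $O(n|\ee_n|)$, so for each $z$ Taylor's formula gives
\begin{equation}\label{taylor}
\sum_{j,k}\frac{\partial P}{\partial X_{j,k}}\bigl(\mathbf A(z,\xi)\bigr)\cdot\bigl(A_{j,k}(z,\xi_n)-A_{j,k}(z,\xi)\bigr)=O(n^2\ee_n^2).
\end{equation}
Divide \e{taylor} by $n\ee_n$ and let $n\to\infty$. By \e{vareq}, the polynomial
\begin{equation*}
P_\g:=\sum_{j\,:\,\kappa(\lambda_j)\gqs1}\lambda_j\,\tau_{f_j}(\g)\,\frac{\partial P}{\partial X_{j,1}}
\end{equation*}
vanishes at $\xi$. It is isobaric of smaller weight than $P$, and so $P_\g=0$. This is true for every hyperbolic $\g$, and $\lambda_j\neq0$ when $\kappa(\lambda_j)\gqs1$. Proposition \ref{span} now shows that $P$ involves none of the variables $X_{j,1}$.

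Thus only terms with $k\gqs2$ occur in \e{taylor}. Divide it this time by $\ee_n$ and let $n\to\infty$. We find that
\begin{equation*}
P^*:=\sum_j\sum_{k\gqs2}\mu_k(\lambda_j)\,X_{j,k-1}\frac{\partial P}{\partial X_{j,k}}
\end{equation*}
vanishes at $\xi$. It is also isobaric of smaller weight, and so $P^*=0$. Choose a variable $X_{j,k}$ occurring in $P$ with $k$ as small as possible. Then $2\lqs k\lqs\kappa(\lambda_j)$ and $X_{j,k-1}$ does not occur in $P$. Hence
\begin{equation*}
\frac{\partial P^*}{\partial X_{j,k-1}}=\mu_k(\lambda_j)\frac{\partial P}{\partial X_{j,k}}\neq0,
\end{equation*}
which is a contradiction.
\end{proof}

The complex conjugates $\ov{f_1},\dots,\ov{f_m}$ also satisfy the hypotheses of Theorem \ref{main}, with the same values of $\kappa$. The function $A_k$ made from $\ov f$ is $\ov{B_k(\ov w,\ov z)}$. So Lemma \ref{cont} and Proposition \ref{leaf} have the following counterpart.

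\begin{cor}\label{leafb}
For $\eta\in\mathcal H$ and $w\in\H^-$ there are values $\mathbf B(\eta,w)$ such that $\mathbf B(z_n,w)\to\mathbf B(\eta,w)$ whenever $z_n\to\eta$ in $\H$ with $D(z_n,\ov w)$ bounded. An isobaric polynomial $P$ with $P(\mathbf B(\eta,w))=0$ for one $\eta$ and all $w\in\H^-$ is zero.
\end{cor}

\section{Independence on the upper half plane}\label{mainproof}
We now let both ends of a long geodesic segment tend to the boundary. The raised functions, the lowered functions and the $f_j$ themselves then grow at three different rates, and this allows us to separate them.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a nonzero polynomial $P(\mathbf T,\mathbf X,\mathbf Y)$ vanishes on $\H$ when we substitute
\begin{equation*}
T_j=f_j,\qquad X_{j,k}=R^kf_j,\qquad Y_{j,k}=L^kf_j.
\end{equation*}
Each monomial of $P$ has a weight $a$ in $\mathbf X$, and a weight $b$ in $\mathbf Y$ defined in the same way. By \e{cov}, replacing $z$ with $\g z$ multiplies its value by $u^{a-b}$. For fixed $z$ the number $u$ takes infinitely many values as $\g$ runs over $\G$, because it determines $\g^{-1}\infty$. So the parts of $P$ with a given value of $a-b$ vanish separately, and we may assume that $a-b$ is the same for all monomials. By \e{cov} again, such a relation is preserved when each $f_j$ is replaced by $f_j\circ g$ and $\G$ by $g^{-1}\G g$, for any $g\in\SL_2(\R)$. Hence we may also assume that $\infty\notin\mathcal H$. With \e{RL}, the relation extends to
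\begin{equation}\label{rel}
P\bigl(f_j(z,w),\ (z-w)^kA_{j,k}(z,w),\ (w-z)^kB_{j,k}(z,w)\bigr)=0\qquad\text{on }\H\times\H^-.
\end{equation}

By Proposition \ref{span} there are hyperbolic $\g_1,\dots,\g_m\in\G$ such that $\tau(\g_1),\dots,\tau(\g_m)$ is a basis of $\C^m$. Write $\g_l^+$ and $\g_l^-$ for the attracting and repelling fixed points of $\g_l$. Replacing $\g_2,\dots,\g_m$ in turn by conjugates, we can arrange that $\g_{l+1}^+\neq\g_l^-$ for $1\lqs l<m$. Put $\xi:=\g_1^+$ and $\eta:=\g_m^-$. Fix positive integers $p_1,\dots,p_m$ and set
\begin{equation*}
g_n:=\g_1^{np_1}\g_2^{np_2}\cdots\g_m^{np_m},\qquad\mathbf v:=p_1\tau(\g_1)+\cdots+p_m\tau(\g_m).
\end{equation*}

Consider the broken geodesic with vertices $o_l:=\g_1^{np_1}\cdots\g_l^{np_l}o$ for $0\lqs l\lqs m$. Each piece has length $\gg n$. Each also has bounded depth, since it stays near a $\G$-translate of the axis of one of the $\g_l$. The angle at $o_l$ equals the angle subtended at $o$ by $\g_l^{-np_l}o$ and $\g_{l+1}^{np_{l+1}}o$, and this has a positive limit. By (G2), for large $n$ each segment $[o,o_l]$ has bounded depth and passes within a bounded distance of $o_1,\dots,o_{l-1}$.

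Now fix $z\in\H$ and $w\in\H^-$. Lemma \ref{add} and \e{per2} give
\begin{equation}\label{limf}
\bigl(f_1(z,g_nw),\dots,f_m(z,g_nw)\bigr)=n\mathbf v+O(1).
\end{equation}
The depth $D(z,\ov{g_nw})=D(g_n^{-1}z,\ov w)$ is bounded. Since $[o,g_no]$ passes near $\g_1^{np_1}o$ we have $g_nw\to\xi$, and in the same way $g_n^{-1}z\to\eta$. So Lemma \ref{cont}, Corollary \ref{leafb} and \e{trans} show that, for $1\lqs k\lqs\kappa(\lambda_j)$,
\begin{equation}\label{limab}
A_{j,k}(z,g_nw)\to A_{j,k}(z,\xi),\qquad g_n'(w)^kB_{j,k}(z,g_nw)=B_{j,k}(g_n^{-1}z,w)\to B_{j,k}(\eta,w).
\end{equation}
Finally, $g_nw$ is bounded and $d(z,\ov{g_nw})\gg n$. It follows from \e{dist} that
\begin{equation*}
|g_n'(w)|=\frac{|\Im(g_nw)|}{|\Im(w)|}
\end{equation*}
tends to zero exponentially.

Let $b$ be the largest $\mathbf Y$-weight of a monomial of $P$. Among the monomials with this weight, let $q$ be the largest degree in $\mathbf T$. Let $Q\neq0$ be the sum of the terms of $P$ having $\mathbf Y$-weight $b$ and $\mathbf T$-degree $q$. These terms all have the same $\mathbf X$-weight $a$. Evaluate \e{rel} at $(z,g_nw)$, multiply by $n^{-q}g_n'(w)^b$ and let $n\to\infty$. By \e{limf} and \e{limab} the terms outside $Q$ tend to zero, leaving
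\begin{equation*}
(z-\xi)^a(\xi-z)^b\,Q\bigl(\mathbf v,\mathbf A(z,\xi),\mathbf B(\eta,w)\bigr)=0.
\end{equation*}
This holds for all $z$ and $w$. For each $z$, Corollary \ref{leafb} shows that $Q(\mathbf v,\mathbf A(z,\xi),\mathbf Y)$ is the zero polynomial in $\mathbf Y$. Applying Proposition \ref{leaf} to the coefficient of each monomial in $\mathbf Y$ then gives $Q(\mathbf v,\mathbf X,\mathbf Y)=0$. As $p_1,\dots,p_m$ run over the positive integers, the vectors $\mathbf v$ form a Zariski dense subset of $\C^m$. Therefore $Q=0$, and this contradiction proves the theorem.
\end{proof}

\section{Algebraic differential equations}\label{ade}
\begin{proof}[Proof of Theorem \ref{diff}]
The eigenvalues are nonzero, so $1,f_1,\dots,f_m$ are linearly independent. Put $f_{j,k}:=R^kf_j$ for $k\gqs0$ and $f_{j,k}:=L^{-k}f_j$ for $k<0$. These functions are real analytic, and by Theorem \ref{main} their restrictions to $U$ are algebraically independent over $\C$.

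We may adjoin $y$ to $\F$. The family in the theorem is then related to the $f_{j,k}$ by invertible triangular linear transformations over $\F$. So it suffices to show that the $f_{j,k}$ are algebraically independent over $\F$. The derivation $\mathcal D:=2iy\,\partial_z$ preserves $\F$, and \e{RL} and \e{lower} give
\begin{equation}\label{deriv}
\mathcal Df_{j,k}=c_{j,k}f_{j,k+1}-kf_{j,k},\qquad c_{j,k}:=\begin{cases}1&\text{if }k\gqs0;\\-\mu_{|k|}(\lambda_j)&\text{if }k<0.\end{cases}
\end{equation}
Every $c_{j,k}$ is nonzero because $s_j\notin\Z$.

Suppose there is a nonzero polynomial relation $P$ over $\F$, and take one of least total degree. Let $k_0$ and $k_1$ be the least and greatest second indices that occur in it, and let $f_{l,k_1}$ occur. By minimality, the derivative of $P$ with respect to this variable has a nonzero value $S$. For $n\gqs1$, applying $\mathcal D^n$ to the relation and using \e{deriv} shows that $Sf_{l,k_1+n}$ is a polynomial over $\F$ in the other $f_{j,k}$ with $k_0\lqs k\lqs k_1+n$.

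Let $M$ be the number of pairs $(j,k)$ with $k_0\lqs k\lqs k_1+N$. The corresponding functions generate a field over $\F$, and we have just seen that the $N$ generators $f_{l,k_1+1},\dots,f_{l,k_1+N}$ are redundant. Comparing transcendence degrees over $\C$ gives
\begin{equation*}
M\lqs\operatorname{trdeg}_\C\F+M-N.
\end{equation*}
This is false for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dich}]
If $s\notin\Z$, then Theorem \ref{diff} shows that $f$ lies in no differential field of finite transcendence degree.

Suppose that $\lambda=h(1-h)$ with $h\in\Z_{\gqs1}$. Then $\mu_h(\lambda)=0$, so $A_h$ is independent of $w$ by \e{lower}. It has weight $2h$ by \e{trans}, and polynomial growth at the cusps by Lemma \ref{size} and Cauchy's estimates. So it is a holomorphic automorphic form. Let $J$ be a non-constant meromorphic function on the compactification of $\GH$. Then $A_h/(J')^h$ is algebraic over $\C(J)$, and so is the Schwarzian derivative of $J$ divided by $(J')^2$. It follows that $A_h$ and all its derivatives are algebraic over $\C(J,J',J'')$. The same argument applies to the conjugate of $B_h$. By Lemma \ref{ops} and the definitions of $A_k$ and $B_k$, the field generated by $y$, the functions $A_k(z,\ov z)$ and $B_k(z,\ov z)$ with $0\lqs k<h$, and all derivatives of $A_h$ and $B_h$ is a differential field. It contains $f$ and has finite transcendence degree.
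\end{proof}

\section{Products of eigenfunctions and conformal maps}\label{apps}
\begin{proof}[Proof of Corollary \ref{prod}]
Suppose that $P(f_1,\dots,f_m)$ is a finite sum of automorphic eigenfunctions. Adjoin some of the summands to obtain a linearly independent list $1,f_1,\dots,f_{m'}$ whose span contains all of them. Then $P(f_1,\dots,f_m)$ equals a polynomial of degree at most one in $f_1,\dots,f_{m'}$. As $P$ has degree at least $2$, this contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conf}]
The eigenvalues on a compact surface are real. So we may choose linearly independent, real, non-constant eigenfunctions $f_1,\dots,f_m$ and write the coordinates of the map as
\begin{equation*}
x_l=b_l+\sum_{j=1}^mc_{l,j}f_j\qquad(1\lqs l\lqs N)
\end{equation*}
with real coefficients. Weak conformality means that $\sum_l(\partial_zx_l)^2=0$, or equivalently
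\begin{equation*}
\sum_{l=1}^N\Bigl(\sum_{j=1}^mc_{l,j}\,Rf_j\Bigr)^2=0.
\end{equation*}
The eigenvalues of the $f_j$ are positive, so $Rf_1,\dots,Rf_m$ are algebraically independent by Theorem \ref{main}. The coefficient $\sum_lc_{l,j}^2$ of $(Rf_j)^2$ must therefore vanish for each $j$. Hence every $c_{l,j}$ is zero and the map is constant.
\end{proof}

\end{document}
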